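# A compactness theorem for asymptotically scale invariant variational integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Let $\Omega\subset\mathbb R^n$, $n\ge2$, and let $N$ be a closed submanifold of $\mathbb R^L$, or $\mathbb R^L$ itself. We consider integrals $\int F(x,u,\nabla u)$ on $W^{1,n}(\Omega,N)$ whose integrand is $C^1$, strictly convex and asymptotically $n$-homogeneous in $\nabla u$. We prove that weak limits of Palais–Smale sequences are critical points. This extends Wang's compactness theorem for $n$-harmonic maps to functionals that are neither isotropic nor conformally invariant. More precisely, the mass of the first variation is weakly lower semicontinuous in a Finsler norm determined by $F$. Examples show that asymptotic homogeneity cannot be omitted.*

## §1 Introduction

Let $n\ge2$ and let $\Omega\subset\mathbb R^n$ be a bounded domain. Let $N$ be either a closed smooth submanifold of $\mathbb R^L$ or $\mathbb R^L$ itself. We study
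$$E(u)=\int_\Omega F(x,u,\nabla u)\,dx,\qquad u\in W^{1,n}(\Omega,N),$$
where $F:\Omega\times\mathbb R^L\times\mathbb R^{L\times n}\to\mathbb R$ is $C^1$ in $(y,\xi)$. Write $Q=1+|\xi|+|\xi'|$. We call $F$ *regular* if the following two conditions hold.

**(F1)** There is a modulus of continuity $\omega$ such that each of $G=F$, $F_y$, $(1+|\xi|)F_\xi$ satisfies $|G|\le C(1+|\xi|)^n$ and
$$|G(x,y,\xi)-G(x',y',\xi')|\le\omega\big(|x-x'|+|y-y'|+|\xi-\xi'|/Q\big)\,Q^n .$$

**(F2)** For each $\epsilon>0$ there is $c>0$ such that
$$F(x,y,\xi')-F(x,y,\xi)-F_\xi(x,y,\xi)\cdot(\xi'-\xi)\ge cQ^n\quad\text{whenever }|\xi'-\xi|\ge\epsilon Q .$$

To include $H$-systems we allow a Jacobian term. Let $J(\xi)$ be the vector of $n\times n$ minors of $\xi$. Let $H(x,y)$ be a bounded, uniformly continuous matrix field with $HJ\in\mathbb R^L$; it may be zero. Denote by $V_u$ the space of bounded, compactly supported $\varphi\in W^{1,n}(\Omega,\mathbb R^L)$ with $\varphi(x)\in T_{u(x)}N$ a.e. For $\varphi\in V_u$ put
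$$T(u)\varphi=\int_\Omega F_\xi(x,u,\nabla u)\cdot\nabla\varphi+\big(F_y(x,u,\nabla u)+H(x,u)J(\nabla u)\big)\cdot\varphi\;dx. \tag{1.1}$$
When $H=0$, the equation $T(u)=0$ says that $u$ is a critical point of $E$.

**Definition.** *A bounded sequence $\{u_k\}\subset W^{1,n}(\Omega,N)$ is a Palais–Smale sequence if there are $\epsilon_k\to0$ such that*
$$|T(u_k)\varphi|\le\epsilon_k\big(\|\varphi\|_{L^\infty}+\|\nabla\varphi\|_{L^n}\big)\qquad\text{for all }\varphi\in V_{u_k}. \tag{1.2}$$

This allows errors that are small in $(W^{1,n})^*$ and errors that are small in $L^1$. Along such a sequence the lower order terms of (1.1) are bounded only in $L^1$, and they may concentrate.

**Question A.** *If $F$ is regular, does every weak limit $u$ of a Palais–Smale sequence satisfy $T(u)=0$?*

For $n=2$ and conformally invariant problems, an affirmative answer goes back to Bethuel [B]. Other proofs are due to Freire–Müller–Struwe [FMS] and Rivière [R]. For $n\ge3$, Wang [W] treated $F=|\xi|^n$ with a closed target $N$, and Strzelecki and Zatorska-Goldstein [SZ] treated $H$-systems with bounded Lipschitz $H$. See [SS] for a survey, and [MMS] for recent work on the Sacks–Uhlenbeck approximation of $n$-harmonic maps.

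In these works the principal part is the $n$-Laplacian. The proofs of weak compactness use the Jacobian structure of the nonlinearity, which for harmonic maps is exposed by a Coulomb frame. No such structure is available for a general integrand, even when $n=2$ and $F$ is quadratic in $\xi$.

We show that it is enough to assume scale invariance at infinity:

**(F3)** The limit $F^\infty(x,y,\xi)=\lim_{\lambda\to\infty}\lambda^{-n}F(x,y,\lambda\xi)$ exists, uniformly in $x$, $y$ and $|\xi|=1$.

**Theorem B.** *Let $n\ge2$ and let $F$ satisfy (F1)–(F3). If a Palais–Smale sequence converges weakly to $u$ in $W^{1,n}(\Omega,N)$, then $T(u)=0$.*

For closed $N$, only the values of $F$ at $y\in N$ and tangent $\xi$ matter. Suppose that these values are strictly convex and positively $n$-homogeneous in $\xi$, and that $F$ and its first derivatives in $(y,\xi)$ are continuous for $x\in\overline\Omega$. Then the extension (3.1) below satisfies (F1)–(F3), by compactness. This gives the first two cases of the following corollary.

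**Corollary C.** *Weak limits of Palais–Smale sequences, and in particular of solutions, are solutions for:*

1. *$n$-harmonic maps into a closed manifold with a metric of class $C^1$;*
2. *$n=2$, closed $N$, and any positive definite integrand $A^{\alpha\beta}_{ij}(x,u)\,\partial_\alpha u^i\partial_\beta u^j$ with $A$ and $\partial_uA$ continuous on $\overline\Omega\times N$;*
3. *$H$-systems with bounded, uniformly continuous $H$.*

Theorem B is the case $M=0$ of a quantitative statement. Let $\mathbb S=S^{n-1}$. For $y\in N$ and $a\in T_yN$ define
$$\|a\|_{x,y}^n=\inf_{\Theta\in W^{1,n}(\mathbb S,T_yN)}\int_{\mathbb S}F^\infty\big(x,y,\nabla_{\mathbb S}\Theta(\theta)-a\otimes\theta\big)\,d\theta . \tag{1.3}$$
This is a Finsler norm, not necessarily symmetric. For $\varphi\in V_u$ write $[\varphi]_u=\operatorname{ess\,sup}_x\|\varphi(x)\|_{x,u(x)}$.

**Theorem D.** *Let $F$ satisfy (F1)–(F3), and let $u_k\rightharpoonup u$ in $W^{1,n}(\Omega,N)$. Suppose that $M\ge0$, $\epsilon_k\to0$, and*
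$$T(u_k)\varphi\le M[\varphi]_{u_k}+\epsilon_k\big(\|\varphi\|_{L^\infty}+\|\nabla\varphi\|_{L^n}\big)\qquad\text{for all }\varphi\in V_{u_k}. \tag{1.4}$$
*Then $T(u)\varphi\le M[\varphi]_u$ for all $\varphi\in V_u$.*

For $F=|\xi|^n$ the norm (1.3) is a constant multiple of $|a|$. Thus the total variation of the $n$-tension field is weakly lower semicontinuous, for every closed target.

Without (F3), the answer to Question A is negative, even for small perturbations of the $n$-energy.

**Theorem E.** *Let $n\ge2$ and $H=0$. For every small $\epsilon>0$ there are regular integrands $F(y,\xi)$ with $|F-\frac1n|\xi|^n|\le C\epsilon(1+|\xi|^n)$ such that:*

*(a) for $N=S^1$, a Palais–Smale sequence, with errors tending to zero in $(W^{1,n}_0)^*$, converges weakly to a map that is not critical;*

*(b) for $N=\mathbb R$, a sequence of critical points converges weakly to a map that is not critical.*

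Convexity cannot be replaced by quasiconvexity either, by the work of Müller and Šverák [MS]. We do not treat the question, also raised in [W], about $p$-harmonic maps with $p<n$.

The danger in Theorem B is a "strange term" in the sense of Cioranescu–Murat [CM]. It would be produced by many long necks, on which $u_k$ runs along a curve as a function of $\log|x-x_0|$. The norm (1.3) measures the energy of a neck; compare the capacitary formula of Sigalotti [S].

Given a small variation $w$ of $u$, we construct a map $w_k$ that starts from $w$ and pursues $u_k$ down every neck at the same Finsler speed. As in the classical game of simple pursuit, the distance between the two maps does not grow. Neither does the concentrated energy. Convexity turns this comparison into the equation for $u$.

The comparison maps are constructed in §2. Theorems B and D are proved in §3, and Theorem E in §4.

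We write $n'=n/(n-1)$, and $\lambda B$ for the ball concentric with $B$ and $\lambda$ times as large. The mean of $g$ over $B$ is $(g)_B$, and $\mathcal M$ is the uncentered maximal operator.

## §2 The construction of comparison maps

No equation is used in this section. Let $f:\mathbb R^L\times\mathbb R^{L\times n}\to\mathbb R$ be convex and positively $n$-homogeneous in $\xi$, with
$$c_0|\xi|^n\le f(y,\xi)\le C_0|\xi|^n,\qquad |f(y,\xi)-f(y',\xi)|\le C_0\,\omega(|y-y'|)\,|\xi|^n. \tag{2.1}$$
Constants $C$ depend only on $n,L,c_0,C_0,\omega$. For $\Xi:\mathbb S\to\mathbb R^{L\times n}$ and $a\in\mathbb R^L$ put
$$\mathcal N_y(\Xi)=\Big(\int_{\mathbb S}f(y,\Xi)\,d\theta\Big)^{1/n},\qquad \|a\|_y=\inf_{\Theta\in W^{1,n}(\mathbb S,\mathbb R^L)}\mathcal N_y(\nabla_{\mathbb S}\Theta-a\otimes\theta).$$
Both are convex and positively homogeneous of degree one. The matrices $\nabla_{\mathbb S}\Theta$ and $a\otimes\theta$ are orthogonal, so $\|a\|_y$ is comparable to $|a|$.

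Let $d(y,y')$ be the infimum of $\int\|\dot c\|_c$ over Lipschitz curves $c$ from $y$ to $y'$. It satisfies the triangle inequality, though it need not be symmetric. By (2.1) and convexity,
$$C^{-1}|a|\le d(y,y+a)\le C_1|a|,\qquad \frac{d(y,y+a)}{\|a\|_y}\to1\quad\text{as }a\to0,\text{ uniformly in }y. \tag{2.2}$$
Given $y',y''$ and $s\ge0$, we can move along almost minimizing curves and pass to a limit. This gives $a'$ with
$$d(y',y'+a')\le s,\qquad d(y'+a',y'')\le\big(d(y',y'')-s\big)_+ . \tag{2.3}$$

**Lemma 2.1.** *For $\epsilon\in(0,1)$ there is $C_\epsilon$ such that the following hold for all $y,a\in\mathbb R^L$.*

*(a) If $\Theta\in W^{1,1}(\mathbb S,\mathbb R^L)$ and $\nabla_{\mathbb S}\Theta-a\otimes\theta=\Xi_1+\Xi_2$, then*
$$\|a\|_y\le(1+\epsilon)\mathcal N_y(\Xi_1)+C_\epsilon\|\Xi_2\|_{L^1(\mathbb S)}.$$

*(b) If $\ell\ge C_\epsilon$, there is a Lipschitz map $V:\mathbb R^n\to\mathbb R^L$, equal to $0$ for $|x|\ge1$ and to $a$ for $|x|\le e^{-\ell}$, with*
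$$|V|+|x||\nabla V|\le C_\epsilon|a|,\qquad \Big(\int f(y,\nabla V)\Big)^{1/n}\le(1+C\epsilon)\,\ell^{-1/n'}\|a\|_y .$$

**Proof.** Let $k$ be a smooth probability density on $SO(n)$. Take its support so close to the identity that $f(y,\xi R)\le(1+\epsilon)^nf(y,\xi)$ there. Define
$$\mathcal A\Xi(\theta)=\int\Xi(R\theta)R\;k(R)\,dR .$$
Then $\mathcal A(a\otimes\theta)=a\otimes\theta$, and $\mathcal A$ maps tangential gradients to tangential gradients. Moreover
$$\mathcal N_y(\mathcal A\Xi)\le(1+\epsilon)\mathcal N_y(\Xi),\qquad \|\mathcal A\Xi\|_{L^\infty}\le C_\epsilon\|\Xi\|_{L^1}.$$
Applying $\mathcal A$ to the identity in (a) proves (a).

Applying $\mathcal A$ to an almost minimizer gives a $\Theta$ of mean zero with
$$|\Theta|+|\nabla_{\mathbb S}\Theta|\le C_\epsilon|a|,\qquad \mathcal N_y(\nabla_{\mathbb S}\Theta-a\otimes\theta)\le(1+\epsilon)^2\|a\|_y .$$
For $t=\log(1/|x|)\in[0,\ell]$ set
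$$V(x)=\ell^{-1}\big(ta+\min(t,1,\ell-t)\,\Theta(x/|x|)\big).$$
Then $\int f(y,\nabla V)\le\ell^{1-n}(1+\epsilon)^{2n}\|a\|_y^n+C_\epsilon\ell^{-n}|a|^n$. This gives (b). ∎

For $u\in W^{1,n}_{\rm loc}(\mathbb R^n,\mathbb R^L)$ put
$$U(x,r)=(u)_{B_r(x)},\qquad \mu=|\nabla u|^n\,dx,\qquad h(x,r)=\int\min\Big(1,\frac r{|x-z|}\Big)\,d\mu(z).$$

**Proposition 2.2.** *For $\epsilon\in(0,1)$ there are $\kappa,\sigma>0$, depending only on $\epsilon,n,L$ and the data in (2.1), with the following property. Let $\nabla u$ be supported in a ball of radius $\varrho$, and let $\mathcal E=\int|\nabla u|^n$. Let $0<r_0\le\varrho$, and let $w_0:\mathbb R^n\to\mathbb R^L$ be Lipschitz. Assume that*
$$\sup_x h(x,r_0/\kappa)\le\sigma^n,\qquad r_0\|\nabla w_0\|_{L^\infty}\le\sigma .$$
*Then there are an open set $Z$ with $|Z|\le C\varrho\,r_0^{n-1}$, and a map $v\in W^{1,n}(\mathbb R^n,\mathbb R^L)$ vanishing off $Z$ with $\int|\nabla v|^n\le C\mathcal E$, such that $w=w_0+v$ satisfies*
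$$d\big(w(x),u(x)\big)\le d\big(w_0(x),U(x,r_0)\big)+\epsilon\quad\text{for a.e. }x. \tag{2.4}$$
*Moreover, for every Lipschitz $\eta$ with $0\le\eta\le1$,*
$$\int\eta f(w,\nabla v)\le\int_Z\eta f(u,\nabla u)+C\big(\epsilon+r_0\|\nabla\eta\|_{L^\infty}\big)\mathcal E. \tag{2.5}$$

**Proof.** We choose $\ell$ large, then $\kappa$ small, then $\sigma$ small. Constants $K$ may depend on $\epsilon,\ell,\kappa$, but not on $\sigma$. Put
$$r_m=e^{-\ell m}r_0,\qquad \beta_m(x)=h(x,r_m/\kappa)^{1/n}\le\sigma\qquad(m\ge0).$$

*Step 1. Selection of annuli.* Call the level $m$ *good for $x$* if
$$\mu\big(B_{\kappa r_m}(x)\big)>\tfrac12\,h(x,r_m/\kappa),$$
and *bad* otherwise. At a bad level,
$$h(x,\kappa r_m/4)\le\mu(B_{\kappa r_m}(x))+\tfrac14h(x,r_m/\kappa)\le\tfrac34h(x,r_m/\kappa).$$
Hence $\beta_{m+j_0}(x)\le(3/4)^{1/n}\beta_m(x)$, where $j_0$ depends only on $\ell$ and $\kappa$. Since $\beta_m(x)$ is nonincreasing in $m$, summation over each residue class modulo $j_0$ gives
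$$\sum_{m\text{ bad for }x}\beta_m(x)\le K\sigma\qquad\text{for every }x. \tag{2.6}$$

If $m$ is good for both $x$ and $x'$, then $2\kappa r_m\le|x-x'|\le r_m/(2\kappa)$ is impossible. Indeed, each of the disjoint balls $B_{\kappa r_m}(x)$ and $B_{\kappa r_m}(x')$ would carry more than half of their joint mass.

Choose a maximal $2\kappa r_m$-separated set among the points for which $m$ is good. Call its elements $x_i$ the *nodes of level $m$*. They are more than $r_m/(2\kappa)$ apart, and every point for which $m$ is good lies within $2\kappa r_m$ of one of them. For such a node put
$$B_i=B_{r_m}(x_i),\qquad A_i=B_i\setminus B_{r_{m+1}}(x_i),\qquad G_i=A_i\setminus\bigcup\{B_j:\ j\text{ has level}>m\}.$$
Let $Z$ be the union of all the $B_i$. The sets $G_i$ are disjoint. We claim that
$$|A_i\setminus G_i|\le C\kappa r_m^n,\qquad \sum_i|B_i|\le C\varrho\,r_0^{n-1}. \tag{2.7}$$

Let $x_j$ be a node of level $l>m$ whose ball meets $B_i$. Then
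$$\mu\big(B_{\kappa r_l}(x_j)\big)>\tfrac12\min\Big(1,\frac{r_l}{5\kappa r_m}\Big)\,\mu(3B_i).$$
For fixed $l$, these small balls are disjoint and lie in $3B_i$.

- If $r_l\ge5\kappa r_m$, then $B_{\kappa r_l}(x_j)$ and $B_{\kappa r_m}(x_i)$ each carry more than half of $\mu(3B_i)$, so they intersect. Thus $B_j$ lies in the ball of radius $r_{m+1}+2\kappa r_m$ about $x_i$.
- If $r_l<5\kappa r_m$, there are at most $10\kappa r_m/r_l$ such nodes. The total volume of their balls, over all such $l$, is at most $C\sum_l\kappa r_mr_l^{n-1}\le C\kappa r_m^n$.

This proves the first bound in (2.7). The same count, with the total mass $\mathcal E$, shows that there are at most $C\varrho/r_m$ nodes of level $m$. This proves the second bound.

*Step 2. The pursuit.* We define Lipschitz maps $w_m$ inductively, starting from $w_0$. For a node of level $m$ put
$$y_i=U(x_i,r_m),\qquad a_i=U(x_i,r_{m+1})-y_i,\qquad y_i'=w_m(x_i),$$
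$$e_i=\sup\big\{|U(x,r)-U(x_i,r)|:\ |x-x_i|\le2\kappa r_m,\ r\in\{r_m,r_{m+1}\}\big\},$$
$$s_i=d(y_i,y_i+a_i)+2C_1e_i .$$
Use (2.3) to choose $a_i'$ with
$$d(y_i',y_i'+a_i')\le s_i,\qquad d(y_i'+a_i',y_i+a_i)\le\big(d(y_i',y_i+a_i)-s_i\big)_+ . \tag{2.8}$$
Let $V_i$ be the map given by Lemma 2.1(b) for $(y_i',a_i')$. Set
$$v_i(x)=V_i\Big(\frac{x-x_i}{r_m}\Big),\qquad w_{m+1}=w_m+\sum_{i\text{ of level }m}v_i .$$
By (2.7), almost every point lies in only finitely many $B_i$. So $v=\sum_iv_i$ is defined a.e.

Poincaré's inequality gives $|U(x,r_{m+1})-U(x,r_m)|\le K\beta_m(x)$ for all $x$. It also gives
$$|a_i|+e_i+|a_i'|+\|v_i\|_{L^\infty}+r_m\|\nabla v_i\|_{L^\infty}\le K\beta_m(x)\qquad\text{for }x\in2B_i. \tag{2.9}$$
Summing a geometric series, we get $r_m\|\nabla w_m\|_{L^\infty}\le K\sigma$.

*Step 3. Proof of (2.4).* Fix $x$ and put $D_m=d(w_m(x),U(x,r_m))$. If $m$ is bad for $x$, then
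$$D_{m+1}\le D_m+K\beta_m(x).$$

Suppose that $m$ is good for $x$. Let $x_i$ be a node of level $m$ with $|x-x_i|\le2\kappa r_m$. We may assume $2\kappa r_m<r_{m+1}/2$, so that $w_{m+1}(x)=w_m(x)+a_i'$. Put $o_m=|w_m(x)-w_m(x_i)|$. By the triangle inequality,
$$d(y_i',y_i+a_i)\le D_m+C_1(o_m+e_i)+d(y_i,y_i+a_i).$$
With (2.8) and the definition of $s_i$, this yields
$$D_{m+1}\le(D_m+C_1o_m-C_1e_i)_++C_1(o_m+e_i)\le\max(D_m,C_1e_i)+2C_1o_m .$$

If a level $l<m$ is good for $x$, the segment $[x,x_i]$ lies in $B_{r_{l+1}}(x_j)$ for a node $x_j$ of level $l$. There $w_{l+1}-w_l$ is constant. So only $w_0$ and the bad levels contribute to $o_m$, and (2.9) gives
$$o_m\le e^{-\ell m}\sigma+K\sum_{l<m,\ l\text{ bad for }x}e^{-\ell(m-l)}\beta_l(x).$$
By (2.6), the sum of $o_m$ over all good levels is at most $K\sigma$. Therefore $D_m\le D_0+K\sigma$ for all $m$. Letting $m\to\infty$ at Lebesgue points of $u$ proves (2.4), once $\sigma$ is small.

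If $x\in G_i$ and $i$ has level $m$, then every level greater than $m$ is bad for $x$, and $w(x)=w_{m+1}(x)$. Hence (2.6) and (2.9) also give
$$|u-y_i|+|w-y_i'|\le K\sigma\qquad\text{a.e. on }G_i. \tag{2.10}$$

*Step 4. The energy of one annulus.* Fix $1<q<n'$. Put
$$g=(\mathcal M|\nabla u|^q)^{1/q},\qquad \tau_i=\|g\|_{L^n(G_i)}.$$
The maximal theorem gives $\sum_i\tau_i^n\le C\mathcal E$.

Let $i$ have level $m$, and let $r\in\{r_m,r_{m+1}\}$. For small $\kappa$, (2.7) shows that $|G_i\cap B_{2r}(x_i)|\ge C^{-1}r^n$. Consequently
$$r\,\big((|\nabla u|^q)_{B_{2r}(x_i)}\big)^{1/q}\le C\tau_i. \tag{2.11}$$
We have $|\nabla_xU(x,r)|\le(|\nabla u|)_{B_r(x)}$. So (2.11) gives $e_i\le C\kappa e^\ell\tau_i$. By (2.7), (2.11) and Hölder's inequality,
$$\int_{A_i\setminus G_i}|x-x_i|^{1-n}|\nabla u|\,dx\le Ce^{(n-1)\ell}\kappa^{1-1/q}\,\tau_i .$$
Take $\kappa$ so small that both quantities are at most $\tau_i$.

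Now set
$$\Theta(\theta)=\int_{r_{m+1}}^{r_m}u(x_i+r\theta)\,\frac{dr}r,\qquad b(\theta)=u(x_i+r_{m+1}\theta)-u(x_i+r_m\theta).$$
Integration along rays gives
$$\nabla_{\mathbb S}\Theta-a_i\otimes\theta=\int_{r_{m+1}}^{r_m}\nabla u(x_i+r\theta)\,dr+(b-a_i)\otimes\theta .$$
By the trace and Poincaré inequalities and (2.11), $\|b-a_i\|_{L^1(\mathbb S)}\le C\tau_i$.

Let $\Xi_1=\int_{r_{m+1}}^{r_m}(1_{G_i}\nabla u)(x_i+r\theta)\,dr$, and let $\Xi_2$ be the rest of the right-hand side. Then $\|\Xi_2\|_{L^1}\le C\tau_i$. Jensen's inequality for the measure $dr/r$ gives
$$\mathcal N_{y_i}(\Xi_1)^n\le\ell^{n-1}I_i,\qquad\text{where }I_i=\int_{G_i}f(y_i,\nabla u)\le C\tau_i^n .$$
For small $\sigma$, we obtain from (2.2), (2.8), (2.9) and Lemma 2.1(a) that
$$\|a_i'\|_{y_i'}\le(1+\epsilon)^2\|a_i\|_{y_i}+C\tau_i\le(1+\epsilon)^3\ell^{1/n'}I_i^{1/n}+C_\epsilon\tau_i .$$
Here $C_\epsilon$ does not depend on $\ell$. Choose $\ell$ with $C_\epsilon\le\epsilon\,\ell^{1/n'}$. Lemma 2.1(b) then gives
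$$\int f(y_i',\nabla v_i)\le I_i+C\epsilon\tau_i^n,\qquad |\nabla v_i|\le C_{\epsilon,\ell}\,\frac{\tau_i}{r_m}. \tag{2.12}$$
By (2.1) and (2.10), for small $\sigma$,
$$\int_{G_i}\eta f(w,\nabla v_i)\le\int_{G_i}\eta f(u,\nabla u)+C\big(\epsilon+r_0\|\nabla\eta\|_{L^\infty}\big)\tau_i^n. \tag{2.13}$$

*Step 5. The overlaps.* Let $R=\sum_i|\nabla v_i|\,1_{A_i\setminus G_i}$. We use the standard duality argument for sparse families. For $\phi\in L^{n'}$ put $\phi^*=(\mathcal M|\phi|^q)^{1/q}$. By (2.7), (2.12) and Hölder's inequality,
$$\int R|\phi|\le C_{\epsilon,\ell}\,\kappa^{1-1/q}\sum_i\tau_i\|\phi^*\|_{L^{n'}(G_i)}\le C_{\epsilon,\ell}\,\kappa^{1-1/q}\,\mathcal E^{1/n}\|\phi\|_{L^{n'}}.$$
So $\|R\|_{L^n}\le\epsilon\,\mathcal E^{1/n}$ for small $\kappa$.

It follows that $\sum v_i$ converges in $W^{1,n}$ and that $\int|\nabla v|^n\le C\mathcal E$. Moreover, $\nabla v$ differs from $\sum_i1_{G_i}\nabla v_i$ by at most $R$. Summing (2.13) over $i$ proves (2.5). ∎

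## §3 Proof of theorems B and D

We first normalize $F$. If $N=\mathbb R^L$, let $\Pi$ and $P$ be the identity. Otherwise let $\Pi$ be the nearest point projection onto $N$. For $y\in N$, let $P(y)=d\Pi(y)$ be the orthogonal projection onto $T_yN$. Replace $F$ by
$$\chi(y)\Big[F\big(x,\Pi(y),d\Pi(y)\xi\big)+|\xi-d\Pi(y)\xi|^n\Big]+(1-\chi(y))\,|\xi|^n, \tag{3.1}$$
where $\chi$ is a cutoff that is supported in a tubular neighborhood of $N$ and equals $1$ near $N$.

This preserves (F1)–(F3). It changes neither $E$ nor $T$ on maps into $N$, because the terms of (1.1) containing $F$ form the derivative of $E(\Pi(u+t\varphi))$ at $t=0$. After the replacement:

- the columns of $F_\xi(x,u,\nabla u)$ are tangent to $N$ when $u$ takes values in $N$;
- $F(x,\Pi(w),\nabla\Pi(w))\le F(x,w,\nabla w)$ when $w$ takes values near $N$;
- $f=F^\infty(x,\cdot,\cdot)$ satisfies (2.1), uniformly in $x$;
- for $y\in N$, the norm of §2 satisfies $\|P(y)a\|_y\le\|a\|_y$ and agrees with (1.3) on $T_yN$.

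The first lemma is proved by a familiar truncation argument; compare [HLM], [DHM].

**Lemma 3.1.** *Under the hypotheses of Theorem D, $\nabla u_k\to\nabla u$ in measure.*

**Proof.** Test (1.4) with $\pm P(u_k)\varphi$. Since $F_\xi$ is tangent, we get
$$\Big|\int F_\xi(x,u_k,\nabla u_k)\cdot\nabla\varphi\Big|\le C\|\varphi\|_{L^\infty}+o(1)\|\nabla\varphi\|_{L^n}$$
for all bounded, compactly supported $\varphi\in W^{1,n}$.

Let $z_k=u_k-u$ and $Q_k=1+|\nabla u_k|+|\nabla u|$. Fix an integer $j$. Among the numbers $2^{-i}/j$, $1\le i\le j$, choose $\delta_k$ such that
$$\int_{\{\delta_k<|z_k|<2\delta_k\}}Q_k^n\le C/j .$$
Put $\psi_k=\min\big(1,(2-|z_k|/\delta_k)_+\big)z_k$. Then $|\psi_k|\le1/j$, and $\psi_k\rightharpoonup0$ in $W^{1,n}$.

Test with $\eta\psi_k$, where $0\le\eta\in C_c^\infty(\Omega)$. Since $F_\xi(x,u_k,\nabla u)$ converges strongly in $L^{n'}$,
$$\limsup_k\int_{\{|z_k|\le\delta_k\}}\eta\,\big(F_\xi(x,u_k,\nabla u_k)-F_\xi(x,u_k,\nabla u)\big)\cdot\nabla z_k\le C/j .$$
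The set $\{|z_k|>\delta_k\}$ has measure tending to zero, and $j$ is arbitrary. By (F2), $|\nabla z_k|/Q_k\to0$ in measure. As $Q_k$ is bounded in $L^n$, the lemma follows. ∎

For the Jacobian term we use the estimate of Coifman–Lions–Meyer–Semmes [CLMS], combined with $\mathcal H^1$–BMO duality [FS]. For compactly supported $v\in W^{1,n}(\mathbb R^n,\mathbb R^n)$ and bounded $\psi\in W^{1,n}(\mathbb R^n)$, it states that
$$\Big|\int\psi\det\nabla v\Big|\le C\|\nabla\psi\|_{L^n}\|\nabla v\|_{L^n}^n. \tag{3.2}$$
The next lemma is a form of Lions' concentration principle [L]; see also [FMS], [SZ].

**Lemma 3.2.** *Let $B\Subset\Omega$ be a ball. Suppose that $u_k\rightharpoonup u$ and $z_k\rightharpoonup z$ in $W^{1,n}(B)$, with $|z_k|\le\delta$. Suppose also that $\nabla u_k\to\nabla u$ in measure and $(1+|\nabla u_k|^n)\,dx\rightharpoonup\nu$. Then, along a subsequence,*
$$H(x,u_k)J(\nabla u_k)\cdot z_k\,dx\rightharpoonup H(x,u)J(\nabla u)\cdot z\,dx+\lambda,$$
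*where $\lambda$ is purely atomic and $|\lambda|\le C\delta\nu$.*

**Proof.** By uniform approximation we may assume that $H$ is Lipschitz. We have
$$J(\nabla u_k)-J(\nabla u)-J(\nabla(u_k-u))\to0\quad\text{in }L^1.$$
So $\lambda$ is a sum of weak limits of expressions $g_k\det\nabla v_k$. Here $v_k\rightharpoonup0$ and $g_k\rightharpoonup g$ in $W^{1,n}$, and $|g_k|\le C\delta$. This proves the bound on $|\lambda|$.

Let $\lambda'$ be one of these limits, and let $\nu'$ be the weak limit of $(|\nabla v_k|^n+|\nabla(g_k-g)|^n)\,dx$. For $\phi\in C_c^\infty(B)$ and smooth $g'$, the weak continuity of determinants gives
$$\int\phi^{n+1}\,d\lambda'=\lim_k\int\phi\,(g_k-g')\det\nabla(\phi v_k).$$
Apply (3.2) and let $g'\to g$ in $W^{1,n}$. We obtain $|\lambda'(B')|\le C\nu'(B')^{1+1/n}$ for closed balls $B'\subset B$. By differentiation of measures, $\lambda'$ is carried by the atoms of $\nu'$. ∎

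**Lemma 3.3.** *Let $u,w$ be $W^{1,n}$ maps into $N$ with $|u-w|\le\delta$. Put $z=P(u)(u-w)$ and $Q=1+|\nabla u|+|\nabla w|$. Then, almost everywhere,*
$$F(x,u,\nabla u)-F(x,w,\nabla w)\le F_\xi(x,u,\nabla u)\cdot\nabla z+F_y(x,u,\nabla u)\cdot z+o(\delta)\,Q^n,$$
*where $o(\delta)$ depends only on $\delta$, $F$ and $N$.*

**Proof.** Put $z'=u-w$, and let
$$D=F(x,u,\nabla w)-F(x,u,\nabla u)+F_\xi(x,u,\nabla u)\cdot\nabla z'\ge0 .$$
Expand in $y$ using (F1). The left-hand side of the asserted inequality then equals
$$F_\xi\cdot\nabla z'+F_y\cdot z'-D+\big(F_y(x,u,\nabla w)-F_y\big)\cdot z'+o(\delta)Q^n,$$
where omitted arguments are $(x,u,\nabla u)$.

Fix $\epsilon>0$. Where $|\nabla z'|\le\epsilon Q$, the fourth term is at most $\omega(\epsilon)\delta Q^n$. Elsewhere it is at most $C\delta Q^n$, which by (F2) is at most $D$ when $\delta$ is small. This proves the inequality with $z'$ in place of $z$.

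Finally, $|z'-z|\le C\delta^2$ and $P(u)(z'-z)=0$. Differentiating the last identity gives $|P(u)\nabla(z'-z)|\le C\delta^2|\nabla u|$. Since $F_\xi$ is tangent, replacing $z'$ by $z$ costs at most $C\delta^2Q^n$. ∎

**Proof of Theorem D.** We pass to subsequences freely. Let $(1+|\nabla u_k|^n)\,dx\rightharpoonup\nu$. Fix $\varphi\in V_u$ with $[\varphi]_u\le1$. For small $t>0$ put
$$w=\Pi(u-t\varphi),\qquad z=P(u)(u-w).$$
Below, the terms $o(t)$ are independent of $k$, and of the cutoff and the covering that we are about to choose.

Let $\epsilon=t^2$, and take $\kappa,\sigma$ from Proposition 2.2. Choose a finite set $\Sigma$ such that the atoms of $\nu$ outside $\Sigma$ have total mass less than $\min(t,\sigma^n)$.

Let $\eta\in C_c^\infty(\Omega\setminus\Sigma)$ with $0\le\eta\le1$. Write $\eta$ as a finite sum $\sum_\alpha\eta_\alpha$ with $0\le\eta_\alpha\in C_c^\infty(B^\alpha)$. We take the balls $B^\alpha$ to have a common radius $\rho$ with $\omega(3\rho)\le\epsilon$. We also require that the closures of the balls $3B^\alpha$ lie in $\Omega\setminus\Sigma$ and have bounded overlap.

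Fix $\alpha$ and write $B=B^\alpha$. Let $f=F^\infty(x_\alpha,\cdot,\cdot)$, where $x_\alpha$ is the center of $B$, and let $d$ be the distance associated with $f$. By (2.2),
$$d(w,u)\le t+o(t)\qquad\text{a.e. on }3B .$$

Choose $\zeta\in C_c^\infty(3B)$ with $\zeta=1$ on $2B$ and $|\nabla\zeta|\le C/\rho$. Define on $\mathbb R^n$
$$\tilde u_k=(u_k)_{3B}+\zeta\,\big(u_k-(u_k)_{3B}\big).$$
By Poincaré's inequality, $\limsup_k\int|\nabla\tilde u_k|^n\le C\nu(\overline{3B})$. By Rellich's theorem, every weak limit of $|\nabla\tilde u_k|^ndx$ has all its atoms smaller than $\sigma^n$.

Choose $r_k\to0$ so slowly that $r_k^{-n}\|u_k-u\|_{L^1(3B)}\to0$. Put
$$w_{0,k}(x)=(\zeta w)_{B_{r_k}(x)}.$$
Then $w_{0,k}\to w$ in $W^{1,n}(B)$, and $r_k\|\nabla w_{0,k}\|_{L^\infty}\to0$.

The function $h_k$ associated with $\tilde u_k$ satisfies, for every $s>0$,
$$h_k(x,r_k/\kappa)\le\int_{B_s(x)}|\nabla\tilde u_k|^n+\frac{Cr_k}{\kappa s}.$$
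By the bound on the atoms, $\sup_xh_k(x,r_k/\kappa)\le\sigma^n$ for large $k$. So Proposition 2.2 applies to $\tilde u_k$ and $w_{0,k}$, with $r_0=r_k$. It gives maps $v_k$ and sets $Z_k$ with $|Z_k|\to0$. Put $\tilde w_k=w_{0,k}+v_k$.

The mean oscillations of $u$ and $w$ on $B_{r_k}(x)$ tend to zero uniformly for $x\in B$. Hence $d\big(w_{0,k}(x),(u_k)_{B_{r_k}(x)}\big)\le t+o(t)$ on $B$ for large $k$. By (2.4),
$$d(\tilde w_k,u_k)\le t+o(t)\qquad\text{a.e. on }B.$$
We may therefore define on $B$
$$w_k=\Pi(\tilde w_k),\qquad z_k^\alpha=P(u_k)(u_k-w_k).$$
These maps converge weakly in $W^{1,n}(B)$ to $w$ and $z$. Since $z_k^\alpha=P(u_k)(u_k-\tilde w_k)+O(t^2)$, we also have
$$\|z_k^\alpha(x)\|_{x,u_k(x)}\le t+o(t). \tag{3.3}$$

We next compare energies, abbreviating $F(x,u,\nabla u)$ to $F[u]$. Recall that $F[w_k]\le F[\tilde w_k]$.

- Off $Z_k$ we have $\tilde w_k=w_{0,k}$, and $w_{0,k}$ converges strongly. For $F[u_k]$ we use Lemma 3.1 and Fatou's lemma.
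- On $Z_k$, whose measure tends to zero, we may replace $F$ by $F^\infty$ and $\nabla\tilde w_k$ by $\nabla v_k$, with errors tending to zero. Freezing $x$ at $x_\alpha$ costs at most $C\epsilon\,\nu(\overline{3B})$ in the limit. Then (2.5) applies.

Altogether,
$$\liminf_k\int\eta_\alpha\big(F[u_k]-F[w_k]\big)\ge\int\eta_\alpha\big(F[u]-F[w]\big)-Ct^2\nu(\overline{3B}). \tag{3.4}$$

Multiply the inequality of Lemma 3.3, for the pair $u_k,w_k$, by $\eta_\alpha$ and integrate. This gives
$$\begin{aligned}
T(u_k)(\eta_\alpha z_k^\alpha)\ge{}&\int\eta_\alpha\big(F[u_k]-F[w_k]\big)+\int F_\xi[u_k]\cdot(z_k^\alpha\otimes\nabla\eta_\alpha)\\
&+\int\eta_\alpha H(x,u_k)J(\nabla u_k)\cdot z_k^\alpha-o(t)\int_B\big(1+|\nabla u_k|^n+|\nabla w_k|^n\big).
\end{aligned}$$
The first integral is controlled by (3.4). The second converges, because $F_\xi[u_k]\rightharpoonup F_\xi[u]$ in $L^{n'}$ by Lemma 3.1, and $z_k^\alpha\to z$ in $L^n$. The third is handled by Lemma 3.2; by the choice of $\Sigma$, the atoms contribute at most $Ct^2$ in total over all $\alpha$. The upper limit of the last integral is at most $C\nu(\overline{3B})+C\int_B|\nabla w|^n$.

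Now sum over $\alpha$. The fields $\varphi_k=\sum_\alpha\eta_\alpha z_k^\alpha\in V_{u_k}$ are bounded in $W^{1,n}\cap L^\infty$. By (3.3) and convexity, $[\varphi_k]_{u_k}\le t+o(t)$. So (1.4) gives
$$Mt+o(t)\ge\int\eta\big(F[u]-F[w]\big)+\int F_\xi[u]\cdot(z\otimes\nabla\eta)+\int\eta\,H(x,u)J(\nabla u)\cdot z .$$

The integrands vanish off $\operatorname{supp}\varphi$, and the finite set $\Sigma$ has zero $n$-capacity. We can therefore let $\eta\to1$ a.e. and $\nabla\eta\to0$ in $L^n$ on $\operatorname{supp}\varphi$. We obtain
$$Mt+o(t)\ge E(u)-E\big(\Pi(u-t\varphi)\big)+\int H(x,u)J(\nabla u)\cdot z=t\,T(u)\varphi+o(t).$$
Divide by $t$ and let $t\to0$. This proves Theorem D. ∎

**Proof of Theorem B.** Apply Theorem D with $M=0$ to $\varphi$ and to $-\varphi$. ∎

## §4 Proof of theorem E

The construction is modelled on the $\log\log$ singularities of Frehse [F]. Consider the scalar integrand
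$$F_0(y,\xi)=\tfrac1n|\xi|^n\big(1+\epsilon\,\beta(y,\log|\xi|)\big).$$
Here $\beta(y,\tau)$ is smooth, vanishes for $\tau\le0$, and is bounded in $C^2$ by an absolute constant. For small $\epsilon$, the Hessian of $F_0$ in $\xi$ is comparable to that of $|\xi|^n$. So $F_0$ is regular, and it remains so after adding a smooth function of $y$ that is bounded in $C^2$.

Let $u$ be a function of $t=\log(1/|x|)$ with $s=\dot u>0$. Put $\tau=\log|\nabla u|=t+\log s$. The Euler–Lagrange equation of $F_0$ reads
$$q=s^{n-1}\big(1+\epsilon(\beta+\beta_\tau/n)\big),\qquad \dot q=\tfrac\epsilon n\,\beta_y\,s^n. \tag{4.1}$$
For small $\epsilon$ this is a smooth system for $(u,q)$ in the region $q>0$. It satisfies $\frac12s^{n-1}\le q\le2s^{n-1}$ and $|d\log q/du|\le C\epsilon$. While $s$ is small we have $\dot\tau\ge\frac12$. So we can define $\beta$ progressively in $\tau$, without affecting the earlier part of a solution.

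Suppose that $\beta=b(\tau)\sin y$ for $y\in[\pi-\frac32,\pi+\frac32]$ modulo $2\pi$. We describe one *cycle*, during which $u$ increases by $2\pi$.

Keep $b=0$ until $u=\pi-1$ modulo $2\pi$. Then raise $b$ to $1$. Lower it to $0$ again, starting no later than $u=\pi+1$. Each transition takes a $\tau$-interval of fixed length, during which $u$ changes by $O(s)$. So for small $s$ we have $\cos u<0$ whenever $b\ne0$, and $q$ does not increase.

The earliest lowering decreases $\log q$ by $O(\epsilon s)$. The latest decreases it by at least $\epsilon/(3n)$. By continuity we can arrange that the cycle multiplies $q$ by exactly $\gamma=e^{-\epsilon/(4n)}$.

Along any succession of cycles in which $q$ decreases from $q_0$ to $q_1$, summation of geometric series gives
$$\int s^n\,dt\le2\int q\,du\le C_\epsilon q_0,\qquad \int dt=\int\frac{du}s\le C_\epsilon\,q_1^{-1/(n-1)}. \tag{4.2}$$

**Proof of (a).** Identify $S^1$ with $\mathbb R/2\pi\mathbb Z$. Take $\beta=b(\tau)\sin y$ and $F=F_0+\epsilon\sin y$, extended as in (3.1). The constant map $0$ is not critical.

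We define $b$ inductively. Suppose that it has been fixed on $(-\infty,\tau_{k-1}]$ and vanishes near $\tau_{k-1}$, and extend it provisionally by zero. For a small $\rho=\rho_k<1/k$, solve (4.1) from $t_0=\log(1/\rho)$ with
$$u=0,\qquad q=q_0,\qquad\text{where }|\mathbb S|\,q_0=\epsilon(2\rho)^n .$$
The solution reaches $u=1$ only at a time comparable to $\rho^{-n'}$. For small $\rho$ we have $\tau>\tau_{k-1}+1$ by then.

Perform $k$ cycles. Stop at $t=t_1$, with $q=q_1\le C\gamma^kq_0$, and let $\tau_k$ be the final value of $\tau$. Extend the solution by constants for $t<t_0$ and $t>t_1$.

Place a copy of this function at the center $x_j$ of each cube of side $2\rho$, from a fixed grid, that is contained in $\Omega$. Call the resulting function $u_k$. By (4.2), $\nabla u_k$ is bounded in $L^n$. Since $u_k$ vanishes on the boundary of every cube, $u_k\rightharpoonup0$.

For a scalar test function $\varphi$, let $\Lambda\varphi$ be $(2\rho)^n$ times the sum of the means of $\varphi$ over the spheres $\partial B_\rho(x_j)$. Define $\Lambda'\varphi$ in the same way, with the radius $e^{-t_1}$. By (4.1),
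$$T(u_k)\varphi=\epsilon\int\varphi\cos u_k-\epsilon\,\Lambda\varphi+\epsilon\,\frac{q_1}{q_0}\,\Lambda'\varphi .$$
By Poincaré's inequality, the first two terms together are $o(1)\|\nabla\varphi\|_{L^n}$. Integration along rays, Hölder's inequality and (4.2) give
$$|\Lambda'\varphi-\Lambda\varphi|\le C\rho\,(t_1-t_0)^{1/n'}\|\nabla\varphi\|_{L^n}\le C_\epsilon\Big(\frac{q_0}{q_1}\Big)^{1/n}\|\nabla\varphi\|_{L^n}.$$
Since $q_1/q_0\to0$, we conclude that $T(u_k)\to0$ in $(W_0^{1,n})^*$. ∎

**Proof of (b).** Let $\psi\in C_c^\infty(0,2\pi)$ agree with $\sin y$ on $[1,5]$. Let $g\in C_c^\infty(-1,1)$ agree with $y$ near $0$. Take
$$\beta(y,\tau)=\sum_{l\ge1}b_l(\tau)\,\psi(y-2\pi l),\qquad F=F_0+\epsilon g(y).$$
Again $0$ is not critical. The equation for $\dot q$ in (4.1) acquires the term $\epsilon e^{-nt}g'(u)$.

For small $\rho$ there is a solution that starts from $u=q=0$ at $t=\log(1/\rho)$ and has $q=\frac\epsilon n(\rho^n-e^{-nt})$ as long as $u$ is near $0$. It leaves this neighborhood at a time comparable to $\rho^{-n'}$, after which the additional term is $o(\rho^n)$ in total. So it reaches $u=2\pi$ with $q$ comparable to $\rho^n$.

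From there on, perform one cycle in each interval $2\pi l\le u\le2\pi(l+1)$, using the switch $b_l$. During the $l$-th cycle, $\tau$ lies between two fixed multiples of $(\rho^n\gamma^l)^{-1/(n-1)}$. These multiples depend on $\epsilon$, but not on $\rho$ or $l$.

Take $\rho=\rho_j=c^j$ for all large $j$, where $c>0$ is small. For each $l$, the ranges of $\tau$ belonging to different $j$ are then disjoint. So a single choice of the functions $b_l$ serves all these solutions at once.

By (4.2), the solution on $B_{\rho_j}$ has $n$-energy at most $C_\epsilon\rho_j^n$. Its flux $q$ vanishes on $\partial B_{\rho_j}$ and tends to zero at the center. Hence the integral (1.1) over $B_{\rho_j}$ vanishes for every bounded $\varphi\in W^{1,n}$, whatever its boundary values.

By Vitali's theorem, we can cover almost all of $\Omega$ by disjoint balls with radii in $\{\rho_j:j\ge k\}$. Place the corresponding solution in each ball. The resulting functions $u_k\in W_0^{1,n}(\Omega)$ are critical points of $E$ with bounded energy, and $u_k\rightharpoonup0$. ∎

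## References

[B] F. Bethuel, *Weak limits of Palais–Smale sequences for a class of critical functionals.* Calc. Var. PDE 1 (1993), 267–310.

[CLMS] R. Coifman, P.-L. Lions, Y. Meyer, S. Semmes, *Compensated compactness and Hardy spaces.* J. Math. Pures Appl. 72 (1993), 247–286.

[CM] D. Cioranescu, F. Murat, *Un terme étrange venu d'ailleurs.* Collège de France Seminar II, Res. Notes in Math. 60, Pitman, 1982, 98–138.

[DHM] G. Dolzmann, N. Hungerbühler, S. Müller, *The $p$-harmonic system with measure-valued right hand side.* Ann. Inst. H. Poincaré Anal. Non Linéaire 14 (1997), 353–364.

[F] J. Frehse, *A note on the Hölder continuity of solutions of variational problems.* Abh. Math. Sem. Univ. Hamburg 43 (1975), 59–63.

[FMS] A. Freire, S. Müller, M. Struwe, *Weak compactness of wave maps and harmonic maps.* Ann. Inst. H. Poincaré Anal. Non Linéaire 15 (1998), 725–754.

[FS] C. Fefferman, E. Stein, *$H^p$ spaces of several variables.* Acta Math. 129 (1972), 137–193.

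[HLM] R. Hardt, F. H. Lin, L. Mou, *Strong convergence of $p$-harmonic mappings.* Pitman Res. Notes Math. Ser. 314, Longman, 1994, 58–64.

[L] P.-L. Lions, *The concentration-compactness principle in the calculus of variations. The limit case, II.* Rev. Mat. Iberoamericana 1, no. 2 (1985), 45–121.

[MMS] D. Martino, K. Mazowiecka, A. Schikorra, *Existence of nontrivial $n$-harmonic maps via min-max methods.* arXiv:2601.05700.

[MS] S. Müller, V. Šverák, *Convex integration for Lipschitz mappings and counterexamples to regularity.* Ann. of Math. 157 (2003), 715–742.

[R] T. Rivière, *Conservation laws for conformally invariant variational problems.* Invent. Math. 168 (2007), 1–22.

[S] L. Sigalotti, *Asymptotic analysis of periodically perforated nonlinear media at the critical exponent.* Commun. Contemp. Math. 11 (2009), 1009–1033.

[SS] A. Schikorra, P. Strzelecki, *Invitation to $H$-systems in higher dimensions: known results, new facts, and related open problems.* EMS Surv. Math. Sci. 4 (2017), 21–43.

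[SZ] P. Strzelecki, A. Zatorska-Goldstein, *A compactness theorem for weak solutions of higher-dimensional $H$-systems.* Duke Math. J. 121 (2004), 269–284.

[W] C. Y. Wang, *A compactness theorem of $n$-harmonic maps.* Ann. Inst. H. Poincaré Anal. Non Linéaire 22 (2005), 509–519.
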